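\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title[Real threefolds fibered in rational surfaces]{Real Threefolds Fibered in Rational Surfaces.\\ The Orientable Real Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective real threefold that maps onto a curve with rational surfaces as general fibers, and assume that $X(\R)$ is orientable. Koll\'ar \cite[1.1]{K4} proved that, up to connected sums with $\RP^3$ and $S^1\times S^2$, a component of $X(\R)$ is a connected sum of lens spaces, is Seifert fibered, or is covered with degree at most $2$ by a torus bundle. The aim of this paper is to decide which of these manifolds occur. Throughout, rational means rational over $\C$, and $\sim$ denotes homeomorphism.

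\begin{thm}\label{main}
Let $X$ be a smooth projective real threefold with $X(\R)$ orientable, and $X\to C$ a morphism onto a real curve whose general fibers are rational surfaces. Then every connected component $M\subset X(\R)$ can be written as
$$M\sim N\ \#\ a\RP^3\ \#\ b(S^1\times S^2),\qquad a,b\ge 0,$$
where $N$ is one of the following.
\begin{enumerate}
\item A connected sum of at most two lens spaces.
\item A Seifert fibered space over $S^2$ or over a nonorientable surface, whose multiplicities are $(p,q)$, $(2,2,p)$ or $(2,2,2,2)$ with $p,q\ge1$.
\item A circle bundle over the torus.
\item A torus bundle over the circle with monodromy of order $3$, $4$ or $6$.
\end{enumerate}
Conversely, every orientable manifold $M$ of this form occurs, with $C=\PP^1$ and $X(\R)\sim M$.
\end{thm}

\begin{rem}
For instance, the Poincar\'e sphere does not occur, and neither does a sum of three lens spaces of order $\geq3$.

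Several related results are known. Mangolte and Welschinger \cite{MW} used symplectic field theory to exclude the $Sol$ manifolds from Koll\'ar's list. Huisman and Mangolte \cite{HM1,HM2} realized every orientable Seifert fibered space and every connected sum of lens spaces on a uniruled threefold. Thus the bounds in (\ref{main}) really come from the fibration. For threefolds fibered in rational curves over a rational surface, Catanese and Mangolte \cite{CM1,CM2}, sharpening \cite{K3}, proved that there are at most $4$ multiple fibers or lens summands, and that their orders satisfy $\sum(1-1/n_i)\le2$.

We keep Koll\'ar's assumption that all of $X(\R)$ is orientable. We do not know whether the list changes if only $M$ is assumed orientable.
\end{rem}

\begin{say}[Reduction to Mori fiber spaces]\label{red}
We may assume that $C$ is smooth and projective. Run the minimal model program for $X$ over $C$ and call the result $\phi:X\dashrightarrow V$. Then $V$ is terminal and $\mathbb Q$-factorial over $\R$. A bar denotes the topological normalization of a real locus, with isolated points discarded. The following facts are proved in \cite[1.1, 1.9, 1.12]{K2}.
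\begin{enumerate}
\item At its real points $V$ is smooth or has isolated hypersurface singularities, and $\phi$ defines a continuous map $X(\R)\to V(\R)$.
\item $\overline{V(\R)}$ is a closed orientable PL 3--manifold.
\item Let $M^*$ be the union of the components of $\overline{V(\R)}$ that contain images of general points of $M$. Then $M$ is a connected sum of the components of $M^*$ and of copies of $\RP^3$ and $S^1\times S^2$.
\end{enumerate}
Note that $M^*$ may be disconnected, so all of its components must be counted together. The first half of (\ref{main}) splits according to the structure of $V$.
\end{say}

\begin{thm}\label{cb}
Assume that the program ends with a contraction $g:V\to S$ onto a surface over $C$. Then (\ref{main}) holds with $N$ as in (\ref{main}.1--3).
\end{thm}

\begin{thm}\label{dp}
Assume that the program ends with a Del Pezzo fibration $f:V\to C$. Then (\ref{main}) holds with $N$ a connected sum of at most two lens spaces, a Seifert fibered space over $S^2$ with multiplicities $(2,2,p)$, or a flat manifold.
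\end{thm}

The six orientable flat 3--manifolds are the 3--torus, the three bundles in (\ref{main}.4), and two Seifert fibered spaces with bases $S^2(2,2,2,2)$ and $\RP^2(2,2)$ \cite{Scott}. So they are all on the list of (\ref{main}).

\begin{rem}
Koll\'ar suggested in \cite[1.4]{K4} that in the Del Pezzo case a single lens space may always suffice. Example (\ref{two}) shows that two can be needed. The multiplicities $(2,2,p)$ arise when a solid torus is glued to the orientable interval bundle over the Klein bottle. In \cite[6.3]{K4} this union is identified with $\RP^3\#\RP^3$, which is correct for one gluing slope only. We therefore do not use the results of \cite{K4} on Del Pezzo fibrations.
\end{rem}

\begin{say}[Method of the proof]
Section 2 proves (\ref{cb}) by combining \cite{K3} with the ruling $S\to C$. For (\ref{dp}) we cut $M^*$ along smooth fibers, as in \cite{K4}. In Section 3 the resulting pieces are determined by a vanishing argument modelled on Mori's study of $\operatorname{gr}^0\omega$ \cite{Mori} and on Reid's study of conductors \cite{Reid}.

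To control the gluing, Section 4 attaches a lattice polygon to each fiber whose real locus is a torus, by counting real conics modulo $2$. This is an algebraic analogue of the convex hull of the boundaries of Maslov index $2$ discs, which is used in symplectic topology to distinguish monotone tori and to restrict their monodromy \cite{Vianna,ASW}. The main point is that the count can be followed through every singular fiber. Section 5 assembles the pieces and Section 6 proves the converse.

Lens spaces have order at least $2$, and $S^3$ is the empty connected sum. A fiber of multiplicity $1$ is an ordinary fiber. We write $B$ for the orientable interval bundle over the Klein bottle. Numbers in references to \cite{K2,K3,K4} follow the arXiv versions.
\end{say}

\section{Conic Bundles over Ruled Surfaces}

\begin{say}\label{known}
Let $g:V\to S$ be as in (\ref{cb}). The general fiber of $S\to C$ is a smooth conic, and $S$ has only Du Val singularities of type $A$ \cite[1.2.7]{MP}. Let $A^\pm_{m-1}$ denote the real singularity $(x^2\pm y^2=z^m)$. The local branches of $S(\R)$ at a point are called its \emph{sheets}.

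By \cite[1.4, 1.9, 3.5, 3.7]{K3}, each component of $M^*$ is of one of two kinds.
\begin{enumerate}
\item It is Seifert fibered over a component of $\overline{S(\R)}$, and the general Seifert fibers are real fibers of $g$.
\item It is a connected sum of lens spaces and copies of $S^1\times S^2$.
\end{enumerate}
Moreover, each fiber of multiplicity $m\ge2$ in (1), and each lens summand of order $m$ in (2), comes from its own fiber of $g$, near which $g$ has the form
$$\bigl((x^2+y^2=z^2)\times\mathbb A^2\bigr)/\Z_m\longrightarrow\mathbb A^2/\Z_m .$$
Here $\Z_m$ acts faithfully by rotations on $(x,y)$ and on $\mathbb A^2$. We call the image of such a fiber a \emph{marked point} of order $m$. It has type $A^+_{m-1}$.

If $m$ is even, a marked point has a second sheet, the image of $\sqrt{-1}\,\R^2$. Over it the conic becomes $x^2+y^2+z^2=0$. Thus the second sheet carries no real fibers.
\end{say}

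\begin{lem}\label{oneF}
All components of $M^*$ map to the same component $F$ of $\overline{S(\R)}$.
\end{lem}

\begin{proof}
Let $P\in V(\R)$ and write the germ of $S$ at $g(P)$ as $\C^2/\Z_n$. A punctured neighborhood of $P$ in $V(\C)$ is simply connected by (\ref{red}.1) and \cite{Milnor}. It stays so after removing the curve $g^{-1}(g(P))$. Hence $g$ lifts to a dominant germ $\tilde g:(V,P)\to(\C^2,0)$.

Exactly one lift $\sigma$ of complex conjugation to $\C^2$ makes $\tilde g$ equivariant, and $\sigma^2=1$ since $\tilde g$ is dominant. The fixed set of $\sigma$ is a disc, so a neighborhood of $P$ in $V(\R)$ maps into a single sheet. Therefore $M\to V(\R)\to S(\R)$ lifts continuously to $\overline{S(\R)}$. As $M$ is connected, we are done.
\end{proof}

\begin{say}[Proof of (\ref{cb})]
Run the minimal model program for $S$ over $C$. By \cite[Sec.~9]{K3} (see also \cite[2.6]{K4}) we get a conic bundle $S'\to C$ whose fibers are irreducible over $\R$. The map $S\to S'$ is a composite of $(1,m)$-blow ups, that is, of blow ups of ideals $(x,y^m)$, at smooth real points or at conjugate pairs of smooth points.

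On the normalized real locus, a real $(1,m)$-blow up replaces a disc by a connected surface with one boundary circle which retracts to an arc or to a circle. This surface is a disc or a M\"obius band. Thus $F\sim F'\# k\RP^2$ for a component $F'$ of $\overline{S'(\R)}$. The new singular point has type $A^-_{m-1}$, and all its sheets lie on one component. It has type $A^+$ only if $m=2$. Hence every marked point of order $\ge3$ is a singular point of $S'$.

Near a singular fiber over a real point, $S'$ has an equation
$$x^2\pm t^\alpha y^2\pm t^\beta z^2=0,\qquad 0\le \alpha\le \beta,\quad \alpha\le1 .$$
The fiber is a pair of conjugate lines or a double line. It contains at most one singular point of $S'$, unless $\alpha=\beta=1$, when it contains two points of type $A_1$. It has no component of odd multiplicity with infinitely many real points, so $t$ does not change sign on $\overline{S'(\R)}$. The real locus of a smooth fiber is a circle or empty. This leaves two possibilities.
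\begin{enumerate}
\item $F'$ is a circle bundle over a circle and meets no singular fiber.
\item $F'$ consists of an open annulus and two ends, each lying over one singular fiber.
\end{enumerate}
In case (2) each end is a point, an arc or a circle, and its regular neighborhood has one boundary circle. So $F'$, and hence $F$, is a sphere or is nonorientable. In both cases $F$ contains at most two marked points of order $\ge3$. This proves (\ref{main}.1) if all components of $M^*$ are as in (\ref{known}.2).

Assume that some component of $M^*$ is as in (\ref{known}.1). It contains the whole real fiber over a general point of $F$, so it equals $M^*$ by (\ref{oneF}). The second sheet of a marked point of even order does not lie on $F$, since it carries no real fibers. So no marked point comes from a $(1,2)$-blow up, and all of them are singular points of $S'$.

In case (1) there are therefore no multiple fibers, and $F$ is a torus or is nonorientable. In case (2) each end contributes the multiplicities $(p)$ or $(2,2)$. This gives (\ref{main}.2--3). \qed
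\end{say}

\section{The Real Points of Singular Fibers}

\begin{say}\label{setup}
In Sections 3--5, $f:V\to C$ is as in (\ref{dp}). Thus $-K_V$ is $f$-ample and every fiber is irreducible over $\R$. Fix $c\in C(\R)$ with local parameter $t$, and write $f^*(c)=mD$ with $D$ reduced. The divisors $K_V$ and $D$ are Cartier at real points, because there the local fundamental groups are trivial. So they have Stiefel--Whitney classes $w_1(K_V)$ and $w_1(D)$ in $H^1(V(\R),\Z_2)$. We use three observations.
\begin{enumerate}
\item By (\ref{red}.2), $w_1(K_V)$ vanishes on every loop that lifts to $\overline{V(\R)}$.
\item If $m$ is odd, then $w_1(D)$ vanishes near $D(\R)$.
\item The real locus of a smooth fiber is orientable. By \cite{Com} it is a union of spheres or a single torus.
\end{enumerate}
\end{say}

\begin{lem}\label{curve}
Assume that $D$ is geometrically irreducible, and let $\Gamma$ be the reduced 1--dimensional part of $\Sing D$.
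\begin{enumerate}
\item $\Gamma$ is smooth at its real points.
\item At most one of the circles of $\Gamma(\R)$ lifts to $\overline{V(\R)}$.
\item If a circle lifts, then $w_1(D)$ is nonzero on it, and $w_1(D)$ is zero on the smooth part of $D(\R)$.
\end{enumerate}
\end{lem}

\begin{proof}
We work over $\C$. For $j=0,1$ set
$$\cF_j=\OO_V(K_V+jD)/\OO_V(K_V+(j-1)D).$$
Then $\cF_1=\omega_D$. The sheaves $\OO_V(iD)$ and $\OO_V(K_V+iD)$ are Cohen--Macaulay \cite[5.25]{KM}. Hence so is $\cF_j$, and its Serre dual is $\OO_V((1-j)D)/\OO_V(-jD)$. The higher direct images of $\OO_V(iD)$ vanish by \cite[1-2-5]{KMM}, since $iD-K_V$ is $f$-ample. Duality gives $H^1(\cF_j)=0$.

Let $\cL_j$ be $\cF_j\otimes\OO_\Gamma$ modulo torsion, and $\cK_j$ the kernel of $\cF_j\to\cL_j$. Then $H^1(\cL_j)$ is the kernel of $H^2(\cK_j)\to H^2(\cF_j)$, so
$$H^1(\cL_j)^*\cong\Hom(\cK_j,\omega_D)/\Hom(\cF_j,\omega_D).$$
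Away from the finite set $\Sing V$, an element of $\Hom(\cK_j,\omega_D)$ is a rational section of $\OO_D((1-j)D)$ that becomes regular after multiplication by the ideal of $\Gamma$.

Let $(R,\mathfrak m)$ be the local ring of $D$ at a generic point of $\Gamma$. It is not regular, so $x\mathfrak m\subset R$ implies $x\mathfrak m\subset\mathfrak m$, and then $x$ is integral over $R$. Our section is therefore regular on the normalization of $D$, outside a finite set. Its $m$th power is a regular function there, hence constant. So $\Hom(\cK_j,\omega_D)$ has dimension at most $1$, and its nonzero elements vanish nowhere.

For $j=1$ the identity of $\omega_D$ spans this space, so $H^1(\cL_1)=0$. For $j=0$ we get $h^1(\cL_0)\le1$. If equality holds, then $\OO_D(D)$ has a trivialization on the smooth part of $D\setminus\Sing V$. It is unique up to a scalar, so it can be chosen real.

Let $n:\tilde\Gamma\to\Gamma$ be the normalization, and let $\tilde\cL_j$ be $n^*\cL_j$ modulo torsion. For suitable $r>0$, the $r$th power of $\tilde\cL_j$ injects into $n^*\OO_V(r(K_V+jD))$. So $\tilde\cL_j$ has negative degree on every component, and there is an exact sequence
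$$0\to H^0(n_*\tilde\cL_j/\cL_j)\to H^1(\cL_j)\to H^1(\tilde\cL_j)\to0 .$$
Take $j=1$. Then $\cL_1=n_*\tilde\cL_1$, which proves (1), since $\cL_1$ is invertible at real points. Also, every component of $\tilde\Gamma$ is a $\PP^1$ on which $\tilde\cL_1$ has degree $-1$. Hence $w_1(K_V)+w_1(D)$ is nonzero on each circle of $\Gamma(\R)$.

If a circle lifts, then $w_1(K_V)$ is zero on it, so $w_1(D)$ is not. Furthermore $\tilde\cL_0$ has even, negative degree on the corresponding component, which thus contributes to $H^1(\tilde\cL_0)$. Now (2) and (3) follow from what we proved about $h^1(\cL_0)$.
\end{proof}

Let $J\subset C(\R)$ be a small closed interval around $c$, and set $V_J=V(\R)\cap f^{-1}(J)$. A \emph{piece} over $c$ is a connected component $Z$ of the preimage of $J$ in $\overline{V(\R)}$. Let $\hat Z$ be obtained by capping the boundary spheres of $Z$ with balls.

\begin{prop}\label{pieces}
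$\hat Z$ is a connected sum of copies of $S^1\times S^2$, of solid tori and of copies of $T^2\times[0,1]$, except that, if $D$ is geometrically irreducible and $m$ is even, the following summands may also occur.
\begin{enumerate}
\item Copies of $\RP^3$.
\item Copies of $B$. Each is a neighborhood of a Klein bottle that contains an open subset of $D(\R)$.
\item One further lens space, called the \emph{extra summand}.
\end{enumerate}
At most one piece over $c$ has an extra summand. Such a piece has no summand $B$, and it contains smooth points of $D(\R)$.
\end{prop}

\begin{proof}
$Z$ is a regular neighborhood of the preimage $K\subset Z$ of $D(\R)$. Its boundary components have genus at most $1$ by (\ref{setup}.3). If $D$ is geometrically reducible, then $D(\R)$ lies in the intersection of two conjugate surfaces. So $K$ is a graph, and $Z$ is a ball or a solid torus.

Let $D$ be geometrically irreducible. A circle of $\Gamma(\R)$ that does not lift is cut into disjoint arcs in $\overline{V(\R)}$. By (\ref{curve}), $K$ is therefore a surface outside a disjoint union of points, arcs and at most one circle. A regular neighborhood $U$ of this set consists of balls and at most one solid torus $U_0$. The closure $\Sigma$ of $K\setminus U$ is a compact surface with boundary on $\partial U$, and $Z$ is a regular neighborhood of $U\cup\Sigma$. If $m$ is odd, or if $U_0$ is present, then $\Sigma$ is 2--sided and hence orientable, by (\ref{setup}.2) and (\ref{curve}.3).

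We simplify as in \cite[6.1]{K4}. Suppose that a curve of $\partial\Sigma$ bounds a disc in $\partial U$. Take an innermost one, and cap $\Sigma$ with a copy of the disc pushed off $U$. The old regular neighborhood is obtained from the new one by attaching a 1--handle. So the boundary components of the new one still have genus at most $1$. Continue until every curve of $\partial\Sigma$ is essential on $\partial U_0$.

Suppose that $U_0$ is present. Originally $\partial\Sigma\cap\partial U_0$ was the transverse zero set of a section of $\OO_V(D)$. So it is dual to $w_1(D)|_{\partial U_0}$, which is nonzero by (\ref{curve}.3). The essential curves are parallel, hence their number is odd. Thus some component of $\Sigma$ with boundary has odd Euler characteristic.

The component $Z_1\supset U_0$ of our neighborhood satisfies $\chi(Z_1)=\frac12\chi(\partial Z_1)\ge0$. This number is the sum of the Euler characteristics of the components of $\Sigma$ with boundary. It follows that one of them is a disc. The union of $U_0$ and a neighborhood of that disc is a lens space, $S^3$ or $S^1\times S^2$, minus a ball. This gives the extra summand. Replace $U_0$ by this union, whose boundary is a sphere, and continue the simplification.

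At the end $\Sigma$ is closed. Each of its components has Euler characteristic $\ge0$, by the genus bound. After capping, their neighborhoods are $S^3$, $\RP^3$, $T^2\times[0,1]$ or $B$, and the second and fourth require $\Sigma$ to be nonorientable.

Finally put the 1--handles back. No boundary of genus $2$ arises, so each handle has a foot on a sphere. After capping, it either forms the connected sum of two components, or adds a summand $S^1\times S^2$, or adds a solid torus summand.
\end{proof}

\section{Real Conics}

\begin{say}\label{slopes}
Let $Y$ be a smooth real Del Pezzo surface with $Y(\R)$ orientable. A \emph{conic class} is a class $A\in\operatorname{Pic}(Y_\C)$ with $A^2=0$ and $-K_Y\cdot A=2$. There are finitely many, and each defines a conic bundle on $Y_\C$. There are no real $(-1)$-curves on $Y$, as they would be 1--sided. So if $A$ is real, its member through a real point is either smooth, or a pair of conjugate lines meeting at that point.

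Assume now that $T=Y(\R)$ is a torus. The critical points of the map $T\to\RP^1$ given by $A$ are local extrema, and $\chi(T)=0$, so there are none. Thus the real members of $A$ define a primitive vector $\pm a(A)\in H_1(T,\Z)$, the \emph{slope} of $A$. For the intersection form on $T$ we have
$$|a(A)\cdot a(A')|\le A\cdot A'\quad\text{and}\quad a(A)\cdot a(A')\equiv A\cdot A'\pmod 2 .$$
Let $W(Y)$ be the set of vectors that are the slope of an odd number of real conic classes, and $\Pi(Y)$ its convex hull. These are locally constant in smooth real families. A primitive vector is \emph{special} if it is parallel to an edge of $\Pi(Y)$.
\end{say}

\begin{lem}\label{polygon}
$\Pi(Y)$ has nonempty interior, and $|\mu\cdot\mu'|\le2$ for any two special vectors $\mu,\mu'$.
\end{lem}

\begin{proof}
By \cite{Com}, $Y$ is the blow up of $\PP^1\times\PP^1$ in at most three conjugate pairs of points. Let $A_1,A_2$ be the two rulings.

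\emph{Degree 8.} The slopes are $(1,0)$ and $(0,1)$. The special vectors are $\pm(1,1)$ and $\pm(1,-1)$.

\emph{Degree 6.} There are three conic classes, all real, and any two have intersection number $1$. In a suitable basis the slopes are $(1,0)$, $(0,1)$ and $(1,1)$. These are also the special vectors, up to sign.

\emph{Degree 4.} Let $p,\bar p,q,\bar q$ be the points blown up. The real conic classes are $A_1$, $A_2$, $A_3=A_1+A_2-E_p-E_{\bar p}$, and $A_i'=-K_Y-A_i$ for $i=1,2,3$. We have $A_i\cdot A_i'=2$, and all other pairs of distinct classes have intersection number $1$. Write the slopes as $a_i,a_i'$, with $a_1=(1,0)$, $a_2=(0,1)$, $a_3=(1,1)$. Then, up to sign,
$$a_1'\in\{a_1,(1,2)\},\qquad a_2'\in\{a_2,(2,1)\},\qquad a_3'\in\{a_3,(1,-1)\}.$$
Any two of the second alternatives have intersection number $\pm3$, so at most one of them occurs. We claim that one does.

No coordinate of $p$ or $q$ is real, and we may assume that their first coordinates lie in the upper half plane. The real members of $A_3$ are graphs of real M\"obius maps through $p$, and those of $A_3'$ are graphs through $q$. If $a_3=\pm a_3'$, we may therefore assume that the second coordinates also lie in the upper half plane. Pass to unit discs, with $p=(0,0)$ and $q=(q_1,q_2)$. No $(1,1)$-curve contains all four points, so $|q_1|\ne|q_2|$; say $|q_2|<|q_1|$. Choose an automorphism $\psi$ of the disc with $\psi(q_1)=q_2/q_1$. The graph of $z\psi(z)$ is a real member of $A_1'$ or $A_2'$, and its slope is not that of a ruling. This proves the claim.

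Hence $W(Y)=\{\pm a_i,\pm a_i'\}$ for one $i$, with $a_i\cdot a_i'=\pm2$. The special vectors $\frac12(a_i\pm a_i')$ form a basis.

\emph{Degree 2.} Here $Y$ is a double plane branched along a quartic with two nested ovals, and $T$ is the double of the annulus between them. Take as a basis of $H_1(T,\Z)$ an oval and the double of a transversal arc. The covering involution $\iota$ acts as $(\alpha,\beta)\mapsto(\alpha,-\beta)$, and $A+\iota A=-2K_Y$ for every conic class.

Let $A$ have slope $(\alpha,\beta)$. Intersecting with the preimage of a line that crosses the inner oval gives $2|\alpha|\le2$. Intersecting with $\iota A$ gives $2|\alpha\beta|\le4$. So all slopes lie in the rectangle $|\alpha|\le1$, $|\beta|\le2$. If $A$ and $A'$ both have slope $(1,2)$, then $A'\cdot\iota A\ge4=A'\cdot(A+\iota A)$, so $A'=A$.

It remains to see that the slope $(1,2)$ occurs. Smooth quartics with two nested ovals form a connected family \cite{Klein}, so one example is enough. Take a small real perturbation of the surface
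$$(ux+vy)^2+4(vx-uy)^2=4(u^2+v^2)z^2\quad\text{in }\PP^2_{x:y:z}\times\PP^1_{u:v}.$$
This is a family of rotating ellipses, whose real locus folds onto the annulus $1\le x^2+y^2\le4$ in the plane $z=1$. Each ellipse goes once around the annulus, and touches its two boundary circles alternately, twice each. So its slope is $(1,\pm2)$, and $\iota$ gives the other sign. Thus $\Pi(Y)$ is the whole rectangle, and the special vectors are $\pm(1,0)$ and $\pm(0,1)$.
\end{proof}

We return to the notation of (\ref{setup}). An \emph{arc} is a parametrized branch $\gamma:[-\epsilon,\epsilon]\to V_J$ of a real algebraic curve that is not contained in a fiber, with $f(\gamma(0))=c$ and $\epsilon$ small. Let $\mathcal A_\pm$ be the set of real conic classes of the fiber through $\gamma(\pm\epsilon)$. For $A\in\mathcal A_\pm$, take the real locus of the member through $\gamma(\pm\epsilon)$ and move the base point along $\gamma$. This defines an element $\ell(A)\in\pi_1(V_J,\gamma(0))$, up to inversion.

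\begin{prop}\label{pairing}
The disjoint union $\mathcal A_+\sqcup\mathcal A_-$ can be divided into pairs $\{A,A'\}$ such that $\ell(A')$ and $\ell(A)^{\pm1}$ have the same class in $H_1(V_J,\Z)$. If $V$ is smooth at $\gamma(0)$, then $\ell(A')=\ell(A)^{\pm1}$ holds in $\pi_1(V_J,\gamma(0))$.
\end{prop}

\begin{proof}
Extend $\gamma(u)$ to complex $u$. The pairs consisting of $u\ne0$ and a conic class of the fiber through $\gamma(u)$ form a finite unramified cover of a punctured disc. Complex conjugation acts on this cover. Each invariant component fills in to a disc $\Delta$ with a real coordinate $s$. The two real radii of $\Delta$ give two elements $A,A'$ of $\mathcal A_+\sqcup\mathcal A_-$, and this defines the pairing.

Over $\Delta\setminus\{0\}$ consider the family of conics through the points $\gamma(u)$. If they are all singular, then $\ell(A)=\ell(A')=1$. Otherwise, closing up and resolving gives a smooth real surface $P\to\Delta$ with general fiber $\PP^1$, a real section, and a real morphism $h:P\to V$.

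Because of the section, $P$ is obtained from a $\PP^1$-bundle by blowing up first real points and then conjugate pairs. Let $\rho:P\to P^r$ contract the conjugate pairs, so that $P(\R)=P^r(\R)$. The central fiber $\sum m_iC_i$ of $P^r$ is a tree of real curves $C_i\cong\PP^1$.

Choose a real divisor $K_V$ whose support does not contain $h(P)$. The $\mathbb Q$-divisor $h^*K_V$ is integral except along curves that map to non-Gorenstein points. These points are not real, so $\rho$ contracts these curves. Hence $H=-\rho_*h^*K_V$ is an integral divisor. Since $-K_V$ is $f$-ample, the integers
$$d_i=H\cdot C_i=-h^*K_V\cdot\rho^*C_i$$
are nonnegative, and $d_i=0$ implies that $h$ is constant on $C_i(\R)$. Furthermore $\sum m_id_i=2$, and $d_i$ is congruent modulo $2$ to the value of $w_1(K_V)$ on the loop $h|_{C_i(\R)}$.

Let $G$ be the graph obtained from $\bigcup C_i(\R)$ by contracting the circles with $d_i=0$. Then $h$ induces a map $G\to V_J$. As $s\to0$ from either side, the real fibers of $P$ converge to loops $\lambda_+$ and $\lambda_-$ in $G$. Both are based at the limit of the section, and their images represent $\ell(A)$ and $\ell(A')$. Each of them runs exactly once along any circle with $m_i=1$.

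The loops $h\circ\lambda_\pm$ are limits of loops in the smooth part of $V(\R)$. So $\lambda_\pm$ lift to
$$\bar G=G\times_{V(\R)}\overline{V(\R)}.$$
By (\ref{setup}.1), a circle with $d_i=1$ does not lift to $\bar G$. In particular $h$ is not constant on it, and $\bar G\to G$ is bijective over all but finitely many of its points. There are three cases.
\begin{enumerate}
\item $G$ is one circle, with $m_i=1$ and $d_i=2$. Both loops run once around it.
\item $G$ is one circle, with $m_i=2$ and $d_i=1$. Then $\bar G$ has no cycles, so both loops are null homotopic.
\item $G$ is a wedge of two circles, with $m_i=d_i=1$. The lift of $\lambda_+$ passes exactly once along every edge of $\bar G$, so all vertices of $\bar G$ have even valence. Neither circle lifts, so the wedge point splits into two vertices of valence $2$. Hence the edges of $\bar G$ form a single circle, and both lifts run once around it.
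\end{enumerate}
In each case $\lambda_-$ is freely homotopic to $\lambda_+^{\pm1}$. The homotopy is based in the first two cases. It is also based in the third if $V$ is smooth at $\gamma(0)$, since then the base point has a unique lift to $\bar G$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{say}\label{crossed}
Call $c\in C(\R)$ \emph{crossed} if $t$ takes both signs in every neighborhood of some point of $M$. In this case the fiber of $X\to C$ over $c$ has a component of odd multiplicity whose real locus meets $M$ in dimension $2$. The image in $V$ of a general transversal curve is a \emph{crossing arc}: an arc along which $t$ changes sign. If $D$ is geometrically irreducible and $m$ is even, then no such arc exists, because $D$ is Cartier at real points. So the summands (\ref{pieces}.1--3) do not occur over crossed points.

If $c$ is not crossed, then $t$ does not change sign on $M^*$ either. Indeed, it would do so across a surface in $D(\R)$, and $\phi^{-1}$ is an isomorphism at a general point of $D$.

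The image of $M$ in $C(\R)$ contains only finitely many points that are not crossed. Cut it open at these points. The map from $M$ lifts to the result, which is therefore connected. Thus $M$ and $M^*$ map onto a circle or a closed interval $I$, and all interior points of $I$ are crossed.
\end{say}

\begin{lem}\label{ends}
Let $Z\subset M^*$ be a piece over $c$, and let $T=Y(\R)$ be a torus in $\partial Z$.
\begin{enumerate}
\item If $T$ and $T'=Y'(\R)$ bound a summand $T^2\times[0,1]$, then the isomorphism $H_1(T,\Z)\cong H_1(T',\Z)$ takes $W(Y)$ to $W(Y')$.
\item If $T$ bounds a summand $B$, then $W(Y)$ is invariant under the deck transformation $r$ of $T$ over the Klein bottle.
\item Let $T$ bound a solid torus summand with meridian $\mu$. If $c$ is crossed, or if $\hat Z$ has an extra summand, then $\mu$ is special.
\end{enumerate}
\end{lem}

\begin{proof}
Apart from isolated points, $V_J$ is obtained from the pieces over $c$ by identifying finitely many points. So the fundamental group of each summand is a free factor of the fundamental group of its component of $V_J$. Recall also that $T$ is the whole real locus of its fiber.

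(1) The tori $T$ and $T'$ lie on opposite sides of $c$, so $c$ is crossed, and a crossing arc joins them. Since $H_1(T,\Z)$ injects into $H_1(V_J,\Z)$, (\ref{pairing}) shows that every slope occurs with the same parity on $Y$ and on $Y'$.

(2) Here $m$ is even. Let $\gamma$ be transversal to $D$ at a general point of the Klein bottle. Both ends of $\gamma$ lie on $T$, and $\gamma$ is a fiber of the interval bundle $B$. The two halves of $\gamma$ give two embeddings of $\pi_1(T)$ into $\pi_1(V_J,\gamma(0))$, which differ by $r$. Now apply the second assertion of (\ref{pairing}).

(3) It is enough to prove that, for each $n>0$, the number of real conic classes of $Y$ with $|\mu\cdot a(A)|=n$ is even. Indeed, let $n$ be the maximum of $a\mapsto\mu\cdot a$ on $\Pi(Y)$, which is positive by (\ref{polygon}). Then this maximum is attained at two distinct points of $W(Y)$, so $\mu$ is parallel to an edge.

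Suppose that $c$ is crossed. There is a homomorphism $H_1(V_J,\Z)\to\Z$ which is $a\mapsto\mu\cdot a$ on $T$ and is zero on the fiber on the other side of $c$. Apply it to (\ref{pairing}) for a crossing arc.

Suppose that $\hat Z$ has an extra summand. Then $m$ is even. Let $\gamma$ be transversal to $D$ at a smooth point of $D(\R)$ in $Z$. Both ends of $\gamma$ lie on $T$. The two resulting images of $\pi_1(T)$ in $\pi_1(V_J,\gamma(0))$ are an infinite cyclic free factor $\Lambda$ and its conjugate $\delta\Lambda\delta^{-1}$, where $\delta$ is $\gamma$ closed up by a path in $T$. The class $w_1(D)$ is zero on $\Lambda$ and nonzero on $\delta$. Hence $\delta\notin\Lambda$, and so $\Lambda\cap\delta\Lambda\delta^{-1}=1$. By (\ref{pairing}), the classes in $\mathcal A_+$ with $\ell(A)\ne1$ are paired among themselves. This is what we needed.
\end{proof}

\begin{say}[Proof of (\ref{dp})]
Cut $M^*$ along smooth fibers into pieces, and cap all boundary spheres. Then reglue along the tori. Up to copies of $S^1\times S^2$ and $\RP^3$, (\ref{pieces}) expresses $M$ as a connected sum of extra summands and of \emph{chains}. A chain is a closed manifold obtained by gluing summands $T^2\times[0,1]$ in a row, and then either closing them up cyclically or attaching a solid torus or a copy of $B$ at each side. By (\ref{ends}.1), the polygon $\Pi$ is constant along a chain.

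A cyclic chain is a torus bundle. Its monodromy preserves $\Pi$, so it has finite order by (\ref{polygon}), and the bundle is flat. In this case $I$ is a circle and all real fibers are connected, so there are no other chains and no extra summands.

Now consider the other chains. Call a terminal summand of a chain \emph{ordinary} if it is a solid torus with special meridian, and \emph{exceptional} otherwise. By (\ref{crossed}) and (\ref{ends}.3), exceptional summands and extra summands occur only over the endpoints of $I$.

Each endpoint carries at most one of them. Indeed, if the nearby real fibers are unions of spheres, there is no terminal summand and at most one extra summand. If they are tori, there is only one piece on that side, and its boundary is connected. If this piece has an extra summand, then its terminal summand is ordinary, by (\ref{pieces}) and (\ref{ends}.3).

It remains to identify the chains.

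(1) \emph{Both terminal summands are ordinary.} The chain is a union of two solid tori whose meridians satisfy $|\mu\cdot\mu'|\le2$. It is $S^1\times S^2$, $S^3$ or $\RP^3$.

(2) \emph{Exactly one is exceptional.} If it is a solid torus, the chain is a lens space, $S^3$ or $S^1\times S^2$. Suppose that it is $B$. Write
$$\pi_1(B)=\langle x,y\mid xyx^{-1}=y^{-1}\rangle,$$
and let $\mu=x^{2\alpha}y^\beta$ be the meridian at the other end. By (\ref{ends}.2), $r\mu=x^{2\alpha}y^{-\beta}$ is also special. So $2|\alpha\beta|\le2$ by (\ref{polygon}). The slopes $x^2$, $y$ and $x^2y^{\pm1}$ give $\RP^3\#\RP^3$, $S^1\times S^2$ and a lens space of order $4$, respectively.

(3) \emph{Both are exceptional.} Then the chain covers all of $I$, so there are no other chains and no extra summands. Two solid tori give a lens space, $S^3$ or $S^1\times S^2$. Since $B$ is Seifert fibered over a disc with multiplicities $(2,2)$, the union of $B$ and a solid torus is $\RP^3\#\RP^3$ or is Seifert fibered over $S^2$ with multiplicities $(2,2,p)$. For two copies of $B$, both deck transformations preserve $\Pi$, so they generate a finite group of linear maps. An invariant flat metric on the torus then gives a flat metric on the chain.

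If no chain is cyclic or of type (3), then each endpoint of $I$ contributes at most one lens space other than $\RP^3$, and nothing else contributes any. This proves (\ref{dp}), and with it the first half of (\ref{main}). \qed
\end{say}

\section{Examples}

\begin{say}\label{compact}
We now prove the converse part of (\ref{main}). It is enough to realize $N$. Indeed, blowing up a real point adds a summand $\RP^3$. Blowing up a curve whose only real point is a node with conjugate branches, and then the resulting singular point, adds a summand $S^1\times S^2$ \cite[1.3]{K2}.

It is also enough to find a quasi-projective threefold $X^0\to\PP^1$ with rational general fibers which is smooth along its real locus and satisfies $X^0(\R)\sim N$. Remove the singular locus and take a smooth compactification $X\to\PP^1$. Then $X^0(\R)$ is compact and dense in $X(\R)$, so the two are equal.
\end{say}

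\begin{exmp}[Torus bundles]
Let $\mathbb S=(x^2+y^2=1)$ be the circle group. A matrix in $SL_2(\Z)$ of order $n\in\{3,4,6\}$ acts on $\mathbb S^2$ by a real automorphism. Let $\Z_n$ act on $\mathbb S^2\times\mathbb S$ by this automorphism and by the rotation of angle $2\pi/n$. The action is free, and we let $X^0\to\mathbb S/\Z_n$ be the quotient.

A real point of $X^0$ comes from a point $p$ with $\bar p=\sigma p$ for some $\sigma\in\Z_n$ with $\sigma^2=1$. No point of $\mathbb S$ satisfies $\bar p=-p$, so $\sigma=1$. Thus $X^0(\R)$ is the torus bundle with the given monodromy. This realizes (\ref{main}.4).
\end{exmp}

\begin{exmp}[Seifert fibered spaces]\label{seifert}
As in \cite{HM1}, we take the unit circle bundle of an algebraic plane bundle over an orbifold. Here the base must be ruled.

\emph{The base.} For the three patterns in (\ref{main}.2), take the surfaces in $\PP^2\times\mathbb A^1_t$ given by
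\begin{align*}
x^2+y^2&=t^p(1-t)^qz^2,\\
x^2+ty^2&=t(1-t)^pz^2,\\
x^2+t(1-t)y^2&=t(1-t)z^2 .
\end{align*}
Complete them to $S\to\PP^1$, with $S$ smooth over $t=\infty$. The component $F\subset\overline{S(\R)}$ over $0\le t\le1$ is a sphere. It passes through every singular point of $S$, with exactly one sheet. These points have type $A^+_{n-1}$, where $n$ runs through the required multiplicities. For (\ref{main}.3), take $S=\PP^1\times\PP^1$ and $F=S(\R)$.

\emph{The plane bundle.} Let $L_0$ and $L_1$ be lines in the fibers of $S_\C$ over $t=0$ and $t=1$. They generate the local class groups at the singular points on them. Set $\Theta=k_0L_0+k_1L_1$, where $k_i$ is prime to the multiplicities on that fiber. For the torus set $\Theta=0$.

Let $\cE$ be the real reflexive sheaf with $\cE_\C=\OO(\Theta)\oplus\OO(\bar\Theta)$, and put
$$E=\operatorname{Spec}_S\bigoplus_{j\ge0}(\operatorname{Sym}^j\cE)^{**}.$$
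Near a singular point $E$ is a quotient $(\C^2\times\C^2)/\Z_n$. Its real part over $F$ is $(\R^2\times\R^2)/\Z_n$, where a generator rotates the two factors through the angles $2\pi/n$ and $\pm2\pi k_i/n$. So we get an oriented plane bundle over the orbifold $F$, with arbitrary prescribed local Seifert invariants.

We modify $(S,\cE)$ in two ways at a smooth point $s\in F$.
\begin{enumerate}
\item Blow up $s$, and replace the pull back of $\cE$ by the kernel of a real surjection onto the structure sheaf of the exceptional curve. This adds a crosscap to $F$. It changes $w_1(F)$ and $w_1(\cE)$ by the same class, so the total space stays orientable.
\item Choose a reduced curve $\Xi\subset S$ whose only real point is $s$, with local equation $u^2+v^2+\text{(higher terms)}$. A section of $S$ by a general positive semidefinite quadric vanishing only at $s$ will do. Choose a local basis $e_1,e_2$ of $\cE$, and map it to the rational functions $1$ and $\pm v/u$ on $\Xi$. Replace $\cE$ by the kernel $\cE'$ of this map. On real points, $\cE'\to\cE$ is an isomorphism except at $s$, where to first order it is multiplication by $u\pm\sqrt{-1}\,v$. So the Euler number changes by $1$ or by $-1$, as we please.
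\end{enumerate}
An oriented Seifert fibered space is determined by its base, its local invariants and its Euler number. For fixed local invariants, the Euler number ranges over a coset of $\Z$ \cite[Sec.~3]{Scott}. Hence every orientable manifold in (\ref{main}.2--3) is the circle bundle of one of our plane bundles over $F$.

\emph{The metric.} Let $S^0\subset S$ be an affine open set containing $S(\R)$. We need a real section $Q$ of $(\operatorname{Sym}^2\cE)^{**}$ over $S^0$ which, in orbifold charts, is positive definite over $F$ and negative definite over the rest of $\overline{S(\R)}$.

Near each real point there is a section over $S^0$ with this property. This is clear at smooth points. At a singular point, use a generator of the invertible sheaf $\OO(\Theta+\bar\Theta)$, with the sign that makes it the standard form on the second factor $\R^2$. If $n$ is even, the real points over the other sheet come from $\sqrt{-1}\,(\R^2\times\R^2)$, where this form is negative definite. Combine finitely many such sections by a partition of unity on $S(\R)$, and approximate the partition uniformly by polynomials. This gives $Q$.

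View $Q$ as a function on $E$ over $S^0$, and set $X^0=(Q=1)$. The groups $\Z_n$ act freely on nonzero real vectors, so $X^0$ is smooth along its real locus. That locus is the unit circle bundle over $F$. The general fiber of $X^0\to\PP^1$ is birational to a conic bundle over a conic, hence is rational. This realizes (\ref{main}.2--3).
\end{exmp}

\begin{exmp}[Two lens spaces]
Take the first surface of (\ref{seifert}), with $\cE$ and $Q$ as there. Embed $S^0$ in an affine space, fix a smooth point $s_0\in F$, and set
$$X^0=\bigl(Q=\|s-s_0\|^2-\epsilon^2\bigr)\qquad\text{for small }\epsilon>0 .$$
Then $X^0$ is smooth along its real locus. This locus maps onto the disc obtained from $F$ by removing a small open disc around $s_0$. The map is a Seifert fibration over the interior, and the fibers collapse to points over the boundary.

An arc separating the two cone points has a sphere as preimage. Cutting along it shows that $X^0(\R)$ is the connected sum of two lens spaces of orders $p$ and $q$, where order $1$ means $S^3$. As $k_0$ and $k_1$ vary, we get all pairs of oriented lens spaces of these orders. This realizes (\ref{main}.1) and completes the proof of (\ref{main}). \qed
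\end{exmp}

\begin{exmp}[Two lens spaces in a Del Pezzo fibration]\label{two}
Let $V'\subset\PP^3\times\PP^1$ be the quadric bundle
$$(t_0^2+t_1^2)\,xy=t_0t_1(z^2+w^2),$$
and let $V$ be its quotient by the involution
$$\tau:(x:y:z:w;\ t_0:t_1)\mapsto(y:-x:w:-z;\ t_0:-t_1).$$
The singular points of $V'$ are nonreal nodes. The fixed points of $\tau$ are the nodes $(x=y=z^2+w^2=t_0t_1=0)$, and they give terminal points of type $cA/2$ on $V$. The generic fiber of $V\to\PP^1/\tau$ has Picard number $1$, and all fibers are irreducible over $\R$. So $V$ is a Del Pezzo fibration satisfying the conditions of \cite[1.3]{K4}.

No point $p\in\PP^3$ satisfies $\bar p=\tau p$, hence $V(\R)=V'(\R)/\tau$ is smooth. The real fibers of $V'$ are spheres, except over $t_0t_1=0$, where they are pairs of planes. A neighborhood of such a pair is $\RP^3$ minus two balls. The involution acts freely on it, preserves its orientation and exchanges the two planes. The quotient is a lens space of order $4$ minus a ball. Therefore $V(\R)$ is the connected sum of two lens spaces of order $4$.
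\end{exmp}

\end{document}
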